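\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amssymb,mathtools,enumerate,hyperref}
\counterwithin{section}{part}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\bn}{\mathbf n}
\newcommand{\be}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\disc}{disc}

\title[Torsion and point counting]{Torsion of abelian varieties in almost linear time and point counting in fixed genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

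\begin{document}

\begin{abstract}
We show that the $\ell$-torsion of an abelian variety of fixed dimension $g$ over a large finite field can be computed in time almost linear in its order $\ell^{2g}$. The proof replaces multiplication by $\ell$ by a chain of relations of low degree, and uses the Woods Hole trace formula to sum over the torsion points before they are known.

As an application, we give a Las Vegas algorithm that computes the zeta function of any curve of genus $g\geqslant2$, or any abelian variety of dimension $g\geqslant2$, over $\FF_q$ in expected time $O((\log q)^{2g+2+\eps})$. The bound is unconditional and holds in every characteristic. It lowers the exponent from $8$ to $6+\eps$ in genus two and from $14$ to $8+\eps$ for hyperelliptic curves of genus three.
\end{abstract}
\maketitle

\part*{Introduction}

Many algorithms reach the arithmetic of an abelian variety through its torsion points. On an elliptic curve, the $\ell$-torsion is described by a division polynomial, which can be written down in time nearly proportional to its degree. In dimension $g$ there are $\ell^{2g}$ torsion points, and they are found by solving a polynomial system. This takes $\widetilde O(\ell^6)$ field operations for Jacobians of genus two \cite{GS12}. For hyperelliptic Jacobians in large characteristic, the known bound is $\ell^{O(g)}$, with an unspecified constant in the exponent \cite{AGS19a}. Our first result reduces the exponent to $2g+\eps$ for all abelian varieties.

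We specify the input through a family, as in \cite{Pil05}. Fix a locally closed subscheme $V$ of an affine space over $\ZZ$, and an abelian scheme $\mathcal A\to V$ of relative dimension $g\geqslant1$. The input is a finite field $k=\FF_q$ and a point $v\in V(k)$, and we put $A=\mathcal A_v$. Lemma \ref{lem:pres} attaches to $v$ an embedding $A\subset\PP^N_k$.

Let $\ell$ be prime to $q$. We identify $A[\ell]$ with its set of geometric points. A \emph{univariate representation} of $A[\ell]$ consists of:
\begin{itemize}
\item linear forms $a,b$ over $k$ such that $b$ has no zero on $A[\ell]$ and $\theta=a/b$ is injective on $A[\ell]$;
\item the polynomial $f=\prod_{P\in A[\ell]}(T-\theta(P))\in k[T]$;
\item the vector $\xi\in(k[T]/f)^{N+1}$ whose value at $\theta(P)$ is the coordinate vector of $P$, scaled so that $b=1$.
\end{itemize}

\begin{maintheorem}[Torsion in almost linear time]\label{thm:torsion}
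Fix $\mathcal A\to V$ and $\eps>0$. There is a Las Vegas algorithm with the following property. Given $k=\FF_q$, a point $v\in V(k)$, and an integer $\ell\geqslant2$ prime to $q$ with $q\geqslant4\ell^{4g}$, it returns a univariate representation of $A[\ell]$ in expected time
\[
O\bigl((\ell^{2g}+\log q)\,\ell^{\eps}(\log q)^{1+\eps}\bigr).
\]
\end{maintheorem}

The output has on the order of $\ell^{2g}\log q$ bits, so the exponent of $\ell$ is optimal up to $\eps$.

The proof writes $\ell=B^t-r$, where $t$ is a large constant and $r=O(B^{t-1})$. We record a point $P$ through its multiples $P,BP,\dots,B^{t-1}P$. Functions on $A[\ell]$ are then represented by tensors with $t$ small factors, and the relation $B^tP=rP$ lets us multiply them by a process of carrying. The same relation exhibits $A[\ell]$ as the fixed locus of a correspondence. A trace formula for this correspondence gives the power sums from which $f$ and $\xi$ are recovered.

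\section*{Application to point counting}

Let $\chi_A\in\ZZ[T]$ be the characteristic polynomial of the Frobenius endomorphism of $A$. It determines the zeta function of $A$ and, if $A$ is the Jacobian of a curve, that of the curve. Schoof \cite{Sch85} showed how to compute it for elliptic curves in time polynomial in $\log q$, by letting Frobenius act on $A[\ell]$ for primes $\ell=O(\log q)$. Pila \cite{Pil90} extended the method to every fixed dimension, with an exponent that grows very quickly with $g$.

The size of this exponent has been studied ever since. Huang--Ierardi \cite{HI98} obtained an exponent polynomial in the degree for plane curves, and Adleman--Huang \cite{AH01} obtained $O(g^2\log g)$ for hyperelliptic curves. The strongest result for large genus is the following.

\begin{theorem*}[Abelard--Gaudry--Spaenlehauer \cite{AGS19a}]
There is a constant $c$ with the following property. For every $g$ and every sufficiently large $q$ of characteristic at least $(\log q)^{cg}$, the zeta function of a hyperelliptic curve of genus $g$ over $\FF_q$ can be computed by a probabilistic algorithm in expected time $(\log q)^{cg}$.
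\end{theorem*}

Two questions remained. The first is whether an exponent linear in $g$ is possible for all curves and abelian varieties. The second is whether the cost can be brought down to the size of the torsion groups themselves, which is $(\log q)^{2g+2+o(1)}$ bits when summed over the primes used. We answer both affirmatively.

\begin{maintheorem}\label{thm:count}
Fix $\mathcal A\to V$ of relative dimension $g\geqslant2$, and fix $\eps>0$. There is a Las Vegas algorithm which, given any finite field $k=\FF_q$ and any $v\in V(k)$, returns $\chi_A$ in expected time
\[
O\bigl((\log q)^{2g+2+\eps}\bigr).
\]
\end{maintheorem}

\begin{corollary*}
Fix $g\geqslant2$, $n$, $\delta$ and $\eps>0$. Let $C\subset\PP^n_{\FF_q}$ be a smooth geometrically connected curve of genus $g$, given as a scheme by linearly independent equations of degree at most $\delta$. Its zeta function can be computed by a Las Vegas algorithm in expected time $O((\log q)^{2g+2+\eps})$. The same holds for hyperelliptic curves of genus $g$ given by Weierstrass equations.
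\end{corollary*}

The tricanonical embedding gives every curve of genus $g$ such a model, with $n=5g-6$ and $\delta=2$.

Theorem \ref{thm:count} needs more than Theorem \ref{thm:torsion}. Computing $q$-th powers on all of $A[\ell]$ by repeated squaring, for every $\ell$, would already give the exponent $2g+3$. We save another factor of $\log q$ by working with the lines in $A[\ell]$ and with a small spanning subset. Our results are asymptotic. The implied constants grow quickly with $g$ and $1/\eps$, and we make no claim about practical performance.

\subsubsection*{Related work}
In genus two, the standard bound is $\widetilde O((\log q)^8)$, due to Gaudry--Schost \cite{GS12}. For hyperelliptic curves of genus three, the bound $\widetilde O((\log q)^{14})$ is stated in \cite{AGS19b}, where the same bound is expected for plane quartics. Smaller exponents are available in the presence of real multiplication \cite{AGS19b,Kie22}. Kieffer \cite{Kie22} also reaches the exponent $6$ on average over the reductions of an abelian surface over a number field, under a hypothesis on Elkies primes. In small characteristic there are the $p$-adic methods, whose cost is exponential in $\log p$; see \cite{Ked01,Har15}.

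We rely on the algorithms of Kedlaya--Umans \cite{KU11}. They have been used to obtain almost linear algorithms for triangular sets by Poteaux--Schost \cite{PS13}, and for bivariate elimination by van der Hoeven--Lecerf \cite{HL21} and Villard \cite{Vil23}. We follow the same general plan, which is to establish fast arithmetic in a finite algebra and then apply power projection. The recovery of a finite scheme from power sums is taken from \cite{Rou99,Sho99,BSS03}. For elliptic curves, the passage from torsion points to cyclic subgroups goes back to Atkin, Elkies and Charlap--Coley--Robbins, and it is combined with fast modular composition in \cite{PS13}.

\subsection*{Conventions}
A finite field is given as $\FF_p[z]$ modulo an irreducible polynomial. Time means bit operations on a random access machine. An \emph{operation} is an arithmetic operation in $k$, and takes time $(\log q)^{1+o(1)}$. A Las Vegas algorithm uses random bits and always returns a correct answer. Implied constants may depend on $\mathcal A\to V$ and $\eps$, but never on $q$, $v$ or $\ell$.

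Products, inverses, greatest common divisors and Pad\'e approximants of univariate polynomials of degree $n$ cost $\widetilde O(n)$ operations \cite{GG13}. For standard facts about abelian varieties we refer to \cite{Mum70}.

\part{Torsion in almost linear time}

In this part we prove Theorem \ref{thm:torsion}. Throughout the paper, $D=\ell^{2g}$.

\section{Outline of the proof}

A form of degree $O(\ell^2)$ on $A$ has $O(D)$ coefficients, so such forms are of the right size to represent functions on $A[\ell]$. However, we cannot afford linear algebra on a space of this dimension. We therefore factor the space as a tensor product of $t$ spaces of forms of degree about $\ell^{2/t}$, and only use linear algebra on one or two factors at a time. Any polynomial-time method then costs $\ell^{O(1/t)}$, which is harmless for large $t$.

Section \ref{sec:prelim} collects these computations in low degree. Section \ref{sec:model} sets up the tensors, and Section \ref{sec:reduce} shows how to multiply them without increasing their degrees. Section \ref{sec:quad} converts a sum over $A[\ell]$ into a weighted sum over an explicit grid of rational points. In Section \ref{sec:assemble} we evaluate $O(D)$ such sums at once and finish the proof.

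\section{Preliminaries}\label{sec:prelim}

For $A\subset\PP^N$, let $\widehat A$ be the affine cone. A \emph{lift} of a geometric point of $A$ is a nonzero vector of $\widehat A$ above it. We write $X=(X_0,\dots,X_N)$ for the coordinates.

\begin{definition}
A \emph{presentation} of $A$ is a projectively normal embedding $A\subset\PP^N$ by the complete linear system of a symmetric line bundle $L$, together with generators of its homogeneous ideal, a lift $o$ of the origin, and forms $Q_{ih}$ of bidegree $(2,2)$ with the following property. If $x,y$ lift $P,P'$, then $Q_{ih}(x,y)=x^+_ix^-_h$ for all $i,h$, for some lifts $x^{\pm}$ of $P\pm P'$.
\end{definition}

\begin{lemma}\label{lem:pres}
Given $v\in V(k)$, a presentation of $A$ can be computed in $O(1)$ operations. The integer $N$, the degree of $A$, and the number and degrees of the generators are bounded.
\end{lemma}

\begin{proof}
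By Noetherian induction, it suffices to treat a dense open subset of an integral $V$. The resulting finite list of strata and formulas is built into the algorithm.

After shrinking, $V$ is affine and there is a symmetric relatively ample line bundle on $\mathcal A$. Let $L$ be its fourth power. It is very ample and projectively normal on every fibre, in any characteristic \cite{Sek77}. Ample bundles on abelian varieties have no higher cohomology, so $\bigoplus_jH^0(\mathcal A,L^j)$ is flat over $V$ and commutes with base change. We may assume that its part of degree one is free. The ring is then a flat quotient of a polynomial ring, so generators of the kernel specialize to generators on each fibre.

Let $s_\pm\colon\mathcal A\times_V\mathcal A\to\mathcal A$ be the sum and difference maps. After shrinking again, $s_+^*L\otimes s_-^*L\cong L^2\boxtimes L^2$. We take $Q_{ih}$ to represent $s_+^*X_i\otimes s_-^*X_h$.
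\end{proof}

Put $S_j=H^0(A,L^j)$, regarded as the forms of degree $j$ on $\widehat A$. For $j\geqslant1$ we have $\dim S_j=(N+1)j^g$. A linear form $b=\sum b_hX_h$ defines an addition law
\begin{equation}\label{eq:add}
x\oplus y=\Bigl(\sum_hb_hQ_{ih}(x,y)\Bigr)_{0\leqslant i\leqslant N}.
\end{equation}
If $x,y$ lift $P,P'$, then $x\oplus y$ is zero when $b$ vanishes at $P-P'$, and is a lift of $P+P'$ otherwise.

Since $[j]^*L\cong L^{j^2}$, multiplication by $j\geqslant0$ is given by a tuple $\Phi_j\in S_{j^2}^{N+1}$ with no common zero on $A$. It is unique up to a scalar. Suppose that $B$ is prime to $q$. The trace of the \'etale cover $[B]$ gives linear maps $\tau\colon S_{jB^2}\to S_j$. Explicitly, if $y$ lifts $P$, then
\begin{equation}\label{eq:tau}
\tau(G)(y)=\sum_{BP'=P}G(x_{P'}),
\end{equation}
where $x_{P'}$ is any lift of $P'$ with $\Phi_B(x_{P'})=y$. In particular,
\begin{equation}\label{eq:proj}
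\tau\bigl(G\cdot(H\circ\Phi_B)\bigr)=\tau(G)\,H.
\end{equation}

\begin{lemma}[Computations in low degree]\label{lem:small}
There is a constant $C$ such that, for $n\geqslant2$ and $q\geqslant Cn$, the following can be computed in an expected number $O(n^{C}\log q)$ of operations:
\begin{enumerate}[(i)]
\item bases and multiplication tables for the $S_j$ with $j\leqslant n$;
\item the tuples $\Phi_j$ with $j^2\leqslant n$;
\item for each $j\leqslant n$, a set $\Gamma_j\subset\widehat A(k)$ such that evaluation $S_j\to k^{\Gamma_j}$ is bijective;
\item the matrices of $\tau\colon S_{jB^2}\to S_j$, for $B$ prime to $q$ with $B^2\leqslant n$ and $jB^2\leqslant n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is linear algebra on polynomials in boundedly many variables.

For (ii), start from $\Phi_0=o$ and $\Phi_1=X$, and solve the linear equations
\[
\Phi_{j+1,i}\,\Phi_{j-1,h}=Q_{ih}(\Phi_j,X)
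\]
for $\Phi_{j+1}$. For any tuple representing $[j+1]$, the two sides are matrices of forms of degree $2j^2+2$ that are nonzero and proportional at every point. Their ratio is a regular function on $A$, hence a constant. So a solution representing $[j+1]$ exists, and it is unique because $A$ is integral.

For the remaining parts, recall that the points of a finite subscheme of $\PP^N$ defined by boundedly many equations of degree $O(n)$ can be listed, each over its field of definition, in $n^{O(1)}\log q$ expected operations. This uses elimination \cite{Laz81} and univariate factorization.

For (iii), start with the empty set. As long as some nonzero $G\in S_j$ vanishes on the set, we add a rational point where $G\neq0$. To find one, intersect $A$ with $g$ uniformly random linear equations. A given $P\in A(k)$ satisfies them with probability $q^{-g}$. Given that it does, each equation contains a given component of the previous intersection with probability at most $1/q$. Hence the intersection is finite with conditional probability at least $1-g\deg A/q\geqslant1/2$.

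Now $\#A(k)\geqslant(\sqrt q-1)^{2g}$, while $G$ has $O(jq^{g-1})$ rational zeros on $A$. So $G$ is nonzero at $q^g/2$ or more rational points. A finite intersection has at most $\deg A$ points. Therefore each trial succeeds with probability at least $1/(4\deg A)$.

For (iv), list the fibre of $[B]$ over the point below each $y\in\Gamma_j$, evaluate \eqref{eq:tau}, and interpolate. No roots need to be extracted: if $y_i\neq0$ and $x$ is any lift of $P'$, then $G(x_{P'})=G(x)(y_i/\Phi_{B,i}(x))^j$.
\end{proof}

We also need transposed multipoint evaluation.

\begin{theorem}[Kedlaya--Umans {\cite[Section 7]{KU11}}]\label{thm:KU}
Fix $m\geqslant1$ and $\delta>0$, and let $d$ be sufficiently large. Given points $z_1,\dots,z_n\in k^m$ and weights $w_1,\dots,w_n\in k$, the $d^m$ sums
\[
\sum_{s=1}^nw_s\,z_{s,0}^{i_0}\cdots z_{s,m-1}^{i_{m-1}}\qquad(0\leqslant i_0,\dots,i_{m-1}<d)
\]
can be computed in time $O\bigl((d^m+n)^{1+\delta}(\log q)^{1+o(1)}\bigr)$.
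\end{theorem}

\section{A tensor model for the torsion}\label{sec:model}

\subsection{Choosing the parameters}
Fix an integer $t\geqslant2$, to be chosen in terms of $\eps$ at the end. Implied constants may depend on $t$. The letter $c$ denotes exponents that depend on $\mathcal A\to V$ but \emph{not} on $t$. A quantity is \emph{small} if it is $O(\ell^{c/t})$. We assume that $\ell$ is large in terms of $t$. For bounded $\ell$, one lists $A[\ell]$ by elimination and obtains $f$ and $\xi$ by interpolation, with $a,b$ chosen as in Section \ref{sec:assemble}.

Choose $B\in\{\lceil\ell^{1/t}\rceil,\lceil\ell^{1/t}\rceil+1\}$ prime to $q$, and put $r=B^t-\ell$. Then $0\leqslant r<B^t-(B-2)^t\leqslant2tB^{t-1}$. So the expansion of $r$ in base $B$ has the form
\begin{equation}\label{eq:digits}
r=\sum_{i=0}^{t-1}r_iB^i,\qquad0\leqslant r_i<B,\qquad r_{t-1}<2t.
\end{equation}
Put $m=2gt^2$, and let $d$ be the least power of $2$ with $d^m\geqslant2D$. Then $d$ has order of magnitude $\ell^{1/t^2}$, and $d^m=O(D)$.

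For a multidegree $\bn=(n_0,\dots,n_{t-1})$, define
\[
S(\bn)=S_{n_0}\otimes\cdots\otimes S_{n_{t-1}},\qquad|\bn|=\sum_in_iB^{2i}.
\]
Elements of $S(\bn)$ are functions of $(x_0,\dots,x_{t-1})\in\widehat A^{\,t}$, and we store them in the product basis. We call $|\bn|$ the \emph{weight}. Every multidegree below satisfies $n_i=O(dB^2)$. For such $\bn$, each factor has small dimension, and
\begin{equation}\label{eq:size}
\dim S(\bn)=O\bigl(d^{gt}B^{2gt}\bigr)=O\bigl(D\ell^{g/t}\bigr).
\end{equation}
We precompute the data of Lemma \ref{lem:small} in these degrees, using $O(\ell^{c/t}\log q)$ expected operations. Put $\Gamma(\bn)=\prod_i\Gamma_{n_i}$. Evaluation $S(\bn)\to k^{\Gamma(\bn)}$ is bijective.

\begin{lemma}\label{lem:tensor}
For $\bn,\bn'$ with entries $O(dB^2)$, each of the following takes $O(D\ell^{c/t})$ operations: evaluating an element of $S(\bn)$ on $\Gamma(\bn')$; interpolating from $\Gamma(\bn)$; multiplying elements of $S(\bn)$ and $S(\bn')$; and writing a given linear form on $S(\bn)$ as a weighted sum over $\Gamma(\bn)$.
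\end{lemma}

\begin{proof}
Evaluation, interpolation and the transpose of interpolation are tensor products of $t$ small matrices. We apply them one factor at a time, and all intermediate arrays satisfy \eqref{eq:size}. To multiply, evaluate on $\Gamma(\bn+\bn')$, multiply pointwise, and interpolate.
\end{proof}

\subsection{Imposing the torsion relation}
Fix a linear form $b$. The computations below can be carried out for any $b$. In statements about their values on $A[\ell]$, we assume that $b$ has no zero on $A[\ell]$.

Write $\Phi=\Phi_B$, let $\Phi^i$ be its $i$-th iterate, and define
\begin{align*}
\iota(x)&=(x,\Phi(x),\dots,\Phi^{t-1}(x)),\\
W(x_0,\dots,x_{t-1})&=\bigl(\cdots(\Phi_{r_0}(x_0)\oplus\Phi_{r_1}(x_1))\oplus\cdots\bigr)\oplus\Phi_{r_{t-1}}(x_{t-1}).
\end{align*}
If $F\in S(\bn)$, then $F\circ\iota\in S_{|\bn|}$. The map $W$ takes values in $\widehat A$. Its components $W_h$ lie in $S(\be)$ for a multidegree with $e_i\leqslant2^tr_i^2$, and they are computed with $O(1)$ multiplications. By \eqref{eq:digits}, we have $e_i=O(B^2)$ and $e_{t-1}=O(1)$. Hence $|\be|=O(B^{2t-2})$, and
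\begin{equation}\label{eq:Delta}
\Delta\coloneqq B^{2t}-|\be|\quad\text{satisfies}\quad\tfrac12B^{2t}\leqslant\Delta\leqslant B^{2t}.
\end{equation}

\begin{lemma}\label{lem:lift}
Every $P\in A[\ell]$ has a lift $\tilde P$ such that $W(\iota(\tilde P))=\Phi^t(\tilde P)$.
\end{lemma}

\begin{proof}
Let $x$ be any lift of $P$. All points added in the evaluation of $W(\iota(x))$ lie in $A[\ell]$, so $b$ does not vanish at their differences. Thus $W(\iota(x))$ is a lift of $rP$. Since $rP=B^tP$, it is a nonzero multiple of $\Phi^t(x)$. Replacing $x$ by $sx$ multiplies the ratio by $s^{-\Delta}$, and a suitable $s\in\bar k^\times$ makes it $1$.
\end{proof}

Fix such lifts. They occur only in the analysis and are never computed. For a tensor $F$ of any multidegree, put
\[
F[P]=F(\iota(\tilde P))\in\bar k.
\]
Clearly $(FF')[P]=F[P]F'[P]$.

\section{Regularity and reduction}\label{sec:reduce}

We next lower the degrees of a tensor while keeping its values. The following instance of the Castelnuovo--Mumford argument takes the place of division with remainder.

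\begin{lemma}\label{lem:reg}
If $j>(g+1)B^2$, then the map $S_{j-B^2}^{N+1}\to S_j$, $(G_h)\mapsto\sum_hG_h\Phi_{B,h}$, is surjective.
\end{lemma}

\begin{proof}
The $\Phi_{B,h}$ have no common zero, so their Koszul complex
\[
\cdots\to(L^{j-2B^2})^{\oplus\binom{N+1}2}\to(L^{j-B^2})^{\oplus(N+1)}\to L^j\to0
\]
is exact. The last map is surjective on sections if $H^i(A,L^{j-(i+1)B^2})=0$ for all $i\geqslant1$. For $i\leqslant g$ this holds because the bundle is ample. For $i>g$ it holds by dimension.
\end{proof}

Call $\bn$ \emph{reduced} if $n_i<(g+2)B^2$ for every $i$.

\begin{prop}[Reduced multiplication]\label{prop:mult}
Let $F\in S(\bn)$ and $F'\in S(\bn')$, with $\bn,\bn'$ reduced. In $O(D\ell^{c/t})$ operations one can compute $F''\in S(\bn'')$ such that
\[
F''[P]=F[P]F'[P]\qquad\text{for all }P\in A[\ell].
\]
The multidegree $\bn''$ is reduced and depends only on $\bn+\bn'$.
\end{prop}

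\begin{proof}
Start with the product $G=FF'$. While its multidegree is not reduced, take the least $i$ for which the degree in $x_i$ is at least $(g+2)B^2$. Apply a linear right inverse of the map of Lemma \ref{lem:reg} in the $i$-th factor. This is a small matrix, and it gives
\[
G=\sum_hG_h\cdot\Phi_{B,h}(x_i).
\]
If $i<t-1$, replace $G$ by $\sum_hG_h\cdot X_h(x_{i+1})$, and call this a \emph{carry}. If $i=t-1$, replace $G$ by $\sum_hG_hW_h$, and call this a \emph{wrap}. A carry preserves every $G[P]$ by the definition of $\iota$. A wrap does so by Lemma \ref{lem:lift}.

A carry preserves the weight, and a wrap lowers it by $\Delta$. The initial weight is $O(B^{2t})$, so by \eqref{eq:Delta} there are $O(1)$ wraps. Each wrap raises each degree by at most $O(B^2)$. A carry at $i$ lowers the $i$-th degree by $B^2$ and raises the next by $1$. Induction on $i$ now shows that there are $O(1)$ carries at each position.

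Thus the process stops after $O(1)$ moves, and all degrees remain $O(B^2)$. Each move costs $O(D\ell^{c/t})$ operations by Lemma \ref{lem:tensor}. The sequence of moves depends only on the initial multidegree.
\end{proof}

\section{A quadrature formula for the torsion}\label{sec:quad}

A function on $A[\ell]$ is represented by many different tensors, and so far we have no way to read off its values. The next result supplies one.

\begin{prop}\label{prop:quad}
Suppose that $n_i=O(dB^2)$ and $|\bn|=\nu\Delta$ for an integer $\nu\geqslant1$. In $O(D\ell^{c/t})$ operations one can compute a set $\Gamma\subset\widehat A(k)^t$ of size $O(D\ell^{g/t})$ and weights $w\colon\Gamma\to k$ such that
\[
\sum_{x\in\Gamma}w(x)F(x)=\kappa\sum_{P\in A[\ell]}F[P]\qquad\text{for all }F\in S(\bn),
\]
where $\kappa=(B^t/\ell)^g\in k^\times$.
\end{prop}

\begin{proof}
We have $\nu=O(d)$. Put $\bn'=\bn+\nu\be$. Then $n'_i=O(dB^2)$ and $|\bn'|=\nu B^{2t}$. For $F\in S(\bn)$, consider the operator
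\[
K_F\colon S_\nu\to S_\nu,\qquad H\mapsto\tau^t\bigl((F\cdot H(W))\circ\iota\bigr).
\]
We compute its trace in two ways.

\emph{First computation.} The tuple $W\circ\iota$ is everywhere proportional to $\Phi_r$, which has no common zero. Hence $W\circ\iota=z\Phi_r$ for a section $z$ of $L^{|\be|-r^2}$. Put $u=(F\circ\iota)z^\nu$. It is a section of $L^{\nu(B^{2t}-r^2)}$, and
\[
K_F(H)=\tau^t\bigl(u\cdot(H\circ\Phi_r)\bigr).
\]
Let $E=L^\nu$, $\varphi=[B^t]$ and $\psi=[r]$. The tuples $\Phi^t$ and $\Phi_r$ identify $u$ with a map $\psi^*E\to\varphi^*E$, and $K_F$ with $\Tr_\varphi\circ u\circ\psi^*$.

The maps $\varphi$ and $\psi$ agree exactly on $A[\ell]$. At such a point $P$, the map $u$ is an endomorphism of the fibre of $E$ at $\varphi(P)$. By Lemma \ref{lem:lift}, every $H\in S_\nu$ satisfies
\[
u(\tilde P)\,H(\Phi_r(\tilde P))=F[P]\,H(W(\iota(\tilde P)))=F[P]\,H(\Phi^t(\tilde P)).
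\]
So this endomorphism is multiplication by $F[P]$. The Woods Hole formula, recalled in the Appendix, gives
\[
\tr K_F=\kappa\sum_{P\in A[\ell]}F[P].
\]

\emph{Second computation.} Since $B^{2t}$ divides $|\bn'|$, each partial sum $n'_0+\dots+n'_iB^{2i}$ is divisible by $B^{2i+2}$, with quotient $O(d)$. For $G=G_0\otimes\cdots\otimes G_{t-1}\in S(\bn')$, repeated use of \eqref{eq:proj} therefore gives
\[
\tau^t(G\circ\iota)=\tau\bigl(G_{t-1}\,\tau\bigl(\cdots\tau(G_1\,\tau(G_0))\cdots\bigr)\bigr).
\]
All forms on the right have degree $O(dB^2)$, so evaluating this expression takes a small number of operations.

Let $H_j$ be a basis of $S_\nu$, with dual basis $H_j^\vee$. By running through the product basis of $S(\bn')$, we compute the linear forms $G\mapsto H_j^\vee(\tau^t(G\circ\iota))$. By Lemma \ref{lem:tensor}, we write them as weighted sums over $\Gamma=\Gamma(\bn')$, with weights $w_j$. Then
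\[
\tr K_F=\sum_{x\in\Gamma}w(x)F(x),\qquad w(x)=\sum_jw_j(x)H_j(W(x)).
\]
The number of indices $j$ is small, so the total cost is $O(D\ell^{c/t})$.
\end{proof}

\section{Assembling the algorithm}\label{sec:assemble}

Choose linear forms $a,b$ uniformly at random. Call the pair \emph{good} if $b$ has no zero on $A[\ell]$ and $\theta=a/b$ is injective there. A random linear form over $k$ kills a given nonzero vector over $\bar k$ with probability at most $1/q$. So the pair fails to be good with probability at most $(D+\binom D2)/q\leqslant1/2$. We first describe what happens for a good pair.

\subsection{Computing power sums}
Start from the tensors $a^{(0)}=a(x_0)$ and $b^{(0)}=b(x_0)$, whose values we write as $a[P]$ and $b[P]$. Repeated squaring with Proposition \ref{prop:mult} gives, for $0\leqslant j<m$, tensors $a^{(j)},b^{(j)}$ of a common reduced multidegree with
\[
a^{(j)}[P]=a[P]^{d^j},\qquad b^{(j)}[P]=b[P]^{d^j}.
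\]
This takes $O(\log\ell)$ squarings. For $i=\sum_{j<m}i_jd^j$ with $0\leqslant i_j<d$, define
\[
M_i=\prod_{j<m}(a^{(j)})^{i_j}(b^{(j)})^{d-1-i_j}.
\]
We do not compute these tensors. Their multidegree is independent of $i$ and has entries $O(dB^2)$, and
\[
M_i[P]=b[P]^{d^m-1}\theta(P)^i.
\]

Since $\Delta\leqslant B^{2t}$, every residue modulo $\Delta$ has a representative with $t$ digits in base $B^2$. So we can choose $U=\prod_sb(x_s)^{\beta_s}$, with $0\leqslant\beta_s<B^2$, such that the weight of $X_h(x_0)UM_i$ is a positive multiple of $\Delta$. Note that $U[P]\neq0$, since every $B^sP$ lies in $A[\ell]$. Proposition \ref{prop:quad} now gives
\begin{equation}\label{eq:sums}
s_{h,i}\coloneqq\sum_{x\in\Gamma}w(x)X_h(x_0)U(x)M_i(x)=\sum_{P\in A[\ell]}\lambda_P\,\frac{X_h}{b}(P)\,\theta(P)^i,
\end{equation}
where $\lambda_P=\kappa\,U[P]\,b[P]^{d^m}\neq0$.

To compute the $s_{h,i}$, evaluate $U$ and all $a^{(j)},b^{(j)}$ on $\Gamma$. If $b^{(j)}(x)\neq0$, the $j$-th factor of $M_i(x)$ is $b^{(j)}(x)^{d-1}z_j^{i_j}$, where $z_j=a^{(j)}(x)/b^{(j)}(x)$. If $b^{(j)}(x)=0$, it is $a^{(j)}(x)^{d-1}z_j^{d-1-i_j}$, where $z_j=0$ and $0^0=1$.

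Partition $\Gamma$ into $2^m$ classes according to which $b^{(j)}$ vanish. On each class, after reversing the corresponding exponents, the sums have the form of Theorem \ref{thm:KU}. Applying that theorem with $\delta=1/t$, we obtain all $s_{h,i}$ with $i<2D$ in time $O(D\ell^{c/t}(\log q)^{1+o(1)})$.

\subsection{Recovering and certifying the torsion}
Define rational functions
\[
Z_h=\sum_{P\in A[\ell]}\frac{\lambda_P\,(X_h/b)(P)}{T-\theta(P)},\qquad Z=\sum_hb_hZ_h=\sum_{P\in A[\ell]}\frac{\lambda_P}{T-\theta(P)}.
\]
By \eqref{eq:sums}, we know the first $2D$ coefficients of their expansions at infinity. The $\theta(P)$ are distinct and the $\lambda_P$ are nonzero, so the reduced denominator of $Z$ is $f$. Pad\'e approximation therefore recovers $f$, and multiplication recovers the polynomials $fZ$ and $fZ_h$. Finally,
\[
\xi_h=(fZ_h)/(fZ)\bmod f.
\]
These steps take $\widetilde O(D)$ operations.

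\begin{proof}[Proof of Theorem \ref{thm:torsion}]
Run the above computation for a random pair $(a,b)$. Then check that:
\begin{itemize}
\item $f$ is monic and squarefree of degree $D$;
\item $\xi$ satisfies the equations of $A$ modulo $f$, with $b(\xi)=1$ and $a(\xi)=T$;
\item computing $\ell\xi$ by doubling and adding with \eqref{eq:add}, and dividing by the value of $b$ after each step, gives $o/b(o)$.
\end{itemize}
The checks take $\widetilde O(D)$ operations. If a check or a division fails, start again with a new pair.

A good pair passes. Conversely, suppose the checks pass. Then the roots of $f$ give $D$ distinct points of $A[\ell]$, hence all of them, and the output is correct. The expected number of trials is at most two. The expected time is thus
\[
O\bigl((D+\log q)\,\ell^{c/t}(\log q)^{1+o(1)}\bigr),
\]
and it remains to choose $t>c/\eps$.
\end{proof}

\part{Point counting in fixed genus}

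In this part we deduce Theorem \ref{thm:count}. We assume $g\geqslant2$, write $\pi$ for the Frobenius endomorphism of $A$, and put $\chi=\chi_A$.

\section{Outline of the proof}

For a prime $\ell$ of size about $\log q$, we can afford a few modular compositions in degree $D$, but a $q$-th power only in degree $O(D/\ell)$. In Section \ref{sec:lines} we pass from $A[\ell]$ to its set of lines, which has the latter size, and decompose it into Frobenius orbits.

In Section \ref{sec:minpoly} we use one orbit to guess a multiple of the minimal polynomial of $\pi$ on $A[\ell]$. We determine and certify the minimal polynomial on a union of orbits that spans $A[\ell]$. In Section \ref{sec:main}, Chinese remaindering gives the squarefree part of $\chi$. The multiplicities of its factors are read off at a single prime, the only one at which we compute Frobenius on all of $A[\ell]$.

\section{Preliminaries}

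We use the following univariate algorithms.

\begin{theorem}[{\cite[Sections 7 and 8]{KU11}, \cite{GS92}}]\label{thm:uni}
Fix $\delta>0$, and let $f_0\in k[T]$ be monic of degree $n$.
\begin{enumerate}[(i)]
\item For $u,u'\in k[T]$ of degree at most $n$, the composition $u(u')\bmod f_0$ and the minimal polynomial of $u$ modulo $f_0$ can be computed in expected time $O(n^{1+\delta}(\log q)^{1+o(1)})$.
\item If $f_0$ is squarefree and its irreducible factors have the same known degree, they can be found in expected time $O(n^{1+\delta}(\log q)^{2+o(1)})$.
\end{enumerate}
These algorithms are Las Vegas or deterministic.
\end{theorem}

Recall that the roots of $\chi$ have absolute value $\sqrt q$, and that $\pi$ is annihilated by the squarefree part of $\chi$. Moreover, for suitable integers $c_1,\dots,c_g$, the polynomial $\chi$ equals
\begin{equation}\label{eq:sym}
T^{2g}+q^g+\sum_{i=1}^{g-1}c_i\bigl(T^{2g-i}+q^{g-i}T^i\bigr)+c_gT^g.
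\end{equation}

Until Section \ref{sec:main}, fix a prime $\ell\geqslant4g$ that does not divide $q$ and satisfies $q\geqslant4\ell^{4g}$. Let $\mu_\ell\in\FF_\ell[T]$ be the minimal polynomial of $\pi$ on $A[\ell]$. Let $\Lambda$ be the set of one-dimensional subspaces of $A[\ell]$, so that $\#\Lambda=(D-1)/(\ell-1)$. Let $\rho$ be the order of $\pi$ as a permutation of $\Lambda$. We call a line \emph{generic} if its annihilator in $\FF_\ell[T]$ is generated by $\mu_\ell$.

\begin{lemma}\label{lem:linear}
\leavevmode
\begin{enumerate}[(i)]
\item Any set of more than $\#\Lambda/\ell$ lines spans $A[\ell]$.
\item At least half of the lines are generic. The orbit of a generic line consists of exactly $\rho$ generic lines.
\item We have $\rho\leqslant2^{g+1}\ell^g$.
\end{enumerate}
\end{lemma}

\begin{proof}
A proper subspace contains at most $(\ell^{2g-1}-1)/(\ell-1)<\#\Lambda/\ell$ lines. This proves (i).

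A line that is not generic lies in the kernel of $(\mu_\ell/\mu')(\pi)$ for an irreducible factor $\mu'$ of $\mu_\ell$. These are at most $2g$ proper subspaces, so such lines have proportion less than $2g/\ell\leqslant1/2$. The automorphism $\pi$ preserves annihilators. If $\pi^j$ acts on a generic line by a scalar $s$, then $\mu_\ell$ divides $T^j-s$. Hence $\pi^j$ is scalar and $\rho$ divides $j$. This proves (ii).

For (iii), use \eqref{eq:sym} to write $\chi=T^g\eta(T+q/T)$, with $\eta$ monic of degree $g$. Put
\[
R=\FF_\ell[y]/(\eta),\qquad R'=R[T]/(T^2-yT+q).
\]
Then $R'$ acts on $A[\ell]$, with $T$ acting as $\pi$ and $y$ as $\pi+q\pi^{-1}$. The element $T^2/q$ has norm $1$ over $R$. The elements of norm $1$ are the $\alpha+\beta(2T-y)$ with
\[
\alpha^2-(y^2-4q)\beta^2=1.
\]
Since $\ell$ is odd, this affine conic is smooth over $R$. Let $R_0$ be a local factor of $R$, with residue field of size $Q$. The conic has at most $2Q$ points over the residue field, and each has $\#R_0/Q$ lifts to $R_0$. There are at most $g$ local factors, so the group of elements of norm $1$ has order at most $2^g\ell^g$. Thus $\pi^{2j}=q^j$ on $A[\ell]$ for some $1\leqslant j\leqslant2^g\ell^g$.
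\end{proof}

Sharper bounds of type (iii) for symplectic similitudes can be found in \cite{GMPS15}.

\section{Frobenius orbits on the set of lines}\label{sec:lines}

Call a computation \emph{affordable} if it takes expected time
\[
O\bigl((D+D\ell^{-1}\log q)\,\ell^\eps(\log q)^{1+\eps}\bigr).
\]
By Theorem \ref{thm:torsion}, computing a univariate representation $(a,b,f,\xi)$ of $A[\ell]$ is affordable. We fix one.

For a $\pi$-stable subset $Y\subset A[\ell]$, put $f_Y=\prod_{P\in Y}(T-\theta(P))$ and $R_Y=k[T]/f_Y$. We regard elements of $R_Y$ as functions on $Y$. Reducing $\xi$ gives a point $\xi_Y\in A[\ell](R_Y)$.

Since $b$ has no zero on $A[\ell]$, every element of $A[\ell](R_Y)$ has a unique coordinate vector with $b=1$. Formula \eqref{eq:add} adds any two such elements in $\widetilde O(\#Y)$ operations. Applying $\pi$ means raising the coordinates to the $q$-th power, which takes $\widetilde O(\#Y)\log q$ operations.

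\begin{prop}\label{prop:orbits}
There is an affordable computation that finds $\rho$ and lists the $\pi$-orbits of size $\rho$ in $\Lambda$, each encoded by an irreducible polynomial. Given any collection of these orbits, it is affordable to compute $f_Y$, where $Y$ is the set of nonzero points on their lines.
\end{prop}

\begin{proof}
Put $Y_0=A[\ell]\setminus\{0\}$, so that $f_{Y_0}=f/(T-\theta(0))$. Choose a primitive root $\gamma$ modulo $\ell$ and a random $s\in k$. In $R_{Y_0}$, define
\[
\sigma_j=\theta(\gamma^j\xi_{Y_0}),\qquad u_j=\prod_{0\leqslant i<j}(s-\sigma_i).
\]
We compute $\sigma_1$ by doubling and adding. Modulo $f_{Y_0}$, we have
\[
\sigma_{j+j'}=\sigma_{j'}(\sigma_j),\qquad u_{j+j'}=u_j\cdot u_{j'}(\sigma_j).
\]
So $O(\log\ell)$ modular compositions give $u=u_{\ell-1}$.

The value $u(P)$ is the product of $s-\theta(P')$ over the nonzero points $P'$ on the line through $P$. As polynomials in $s$, these products are distinct for distinct lines and have degree $\ell-1$. Hence $u$ separates the lines with probability at least $1-\ell(\#\Lambda)^2/q\geqslant1/2$. We compute the minimal polynomial $f_\Lambda$ of $u$, and repeat until its degree is $\#\Lambda$. Its roots then correspond to the lines. Since $u(\pi P)=u(P)^q$, its irreducible factors correspond to the orbits.

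Next compute $T^q\bmod f_\Lambda$, using $\widetilde O(D/\ell)\log q$ operations. Any $T^{q^j}\bmod f_\Lambda$ then takes $O(\log j)$ compositions, and it equals $T$ exactly when $\rho$ divides $j$. The integer $\rho$ divides $\#\mathrm{GL}_{2g}(\FF_\ell)$. We factor the latter by trial division of the numbers $\ell^i-1$ with $i\leqslant2g$, in time $\widetilde O(\ell^g)$. Removing prime factors one at a time, we find $\rho$ with $O(\log^2\ell)$ compositions.

For each prime $p'$ dividing $\rho$, remove from $f_\Lambda$ its common factors with $T^{q^{\rho/p'}}-T$. What remains is the product of the irreducible factors of degree $\rho$. We split it by Theorem \ref{thm:uni}(ii), which is affordable since $\deg f_\Lambda=O(D/\ell)$.

Finally, let $f_1$ be the product of the factors encoding a collection of orbits. Then $f_Y=\gcd(f_{Y_0},f_1(u))$, which takes one composition and one greatest common divisor.
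\end{proof}

\section{The minimal polynomial modulo a prime}\label{sec:minpoly}

\begin{prop}\label{prop:minpoly}
There is an affordable Las Vegas algorithm that computes $\mu_\ell$.
\end{prop}

\begin{proof}
\emph{A spanning set.} By Lemma \ref{lem:linear}(ii), the orbits of size $\rho$ contain at least half of the lines. Take just enough of them to have more than $\#\Lambda/\ell$ lines, and let $Y$ be the set of nonzero points on these lines. By Lemma \ref{lem:linear}, the set $Y$ spans $A[\ell]$, and
\[
\#Y\leqslant D/\ell+\ell\rho=O(D/\ell),
\]
because $g+1\leqslant2g-1$. So it is affordable to compute $\pi^i\xi_Y$ for $i\leqslant2g$.

A polynomial $G\in\FF_\ell[T]$ is divisible by $\mu_\ell$ if and only if $G(\pi)\xi_Y=0$. If $\deg G\leqslant2g$, we can now test this with $O(\log\ell)$ additions over $R_Y$.

\emph{A candidate.} Choose one orbit of size $\rho$ uniformly at random. With probability at least $1/2$, its lines are generic. Let $Y'$ be the set of nonzero points on them. Then $\#Y'=O(\ell^{g+1})$, so it is affordable to compute $\pi^i\xi_{Y'}$ for $i\leqslant2g$.

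We look for a polynomial $G$ of the form \eqref{eq:sym}, with $c_i\in\FF_\ell$, such that $G(\pi)\xi_{Y'}=0$. One exists, namely $\chi\bmod\ell$. The condition has the form
\[
\zeta_0+c_1\zeta_1+\dots+c_g\zeta_g=0,
\]
with known $\zeta_i\in A[\ell](R_{Y'})$. We solve it by baby steps and giant steps. List all values of
\[
\sum_{1\leqslant i\leqslant\lceil g/2\rceil}c_i\zeta_i\qquad\text{and}\qquad-\zeta_0-\sum_{i>\lceil g/2\rceil}c_i\zeta_i,
\]
sort the two lists, and find a match. This takes time $\widetilde O(\ell^{\lceil g/2\rceil+g+1})(\log q)^{1+o(1)}$. It is affordable because $\lceil g/2\rceil+g+1\leqslant2g$ for $g\geqslant2$.

\emph{Certification.} Factor $G$ over $\FF_\ell$, and test each of its at most $2^{2g}$ monic divisors on $Y$. If any divisor passes, then $\mu_\ell$ divides $G$, and the passing divisor of least degree is $\mu_\ell$. Otherwise choose another orbit. If the lines of the orbit are generic, then $\mu_\ell$ divides $G$. So the expected number of trials is at most two.
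\end{proof}

\section{Proof of the main results}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:count}]
We may assume that $q$ is large, since bounded $q$ gives finitely many inputs. Write $\chi=\prod_ih_i^{m_i}$, with distinct monic irreducible $h_i\in\ZZ[T]$, and put $h=\prod_ih_i$. The coefficients of $h$ have absolute value at most $(4q)^g$, and
\[
0<|\disc h|\leqslant(4q)^{2g^2}.
\]
By Chebyshev's estimate, there is a constant $C_g$ such that the primes $\ell\nmid q$ with $4g\leqslant\ell\leqslant C_g\log q$ have product greater than $2(4q)^{g+2g^2}$. For large $q$ they all satisfy $q\geqslant4\ell^{4g}$. We compute $\mu_\ell$ for each of them by Proposition \ref{prop:minpoly}. The expected total time is $O((\log q)^{2g+2+2\eps})$.

Since $h(\pi)=0$, each $\mu_\ell$ divides $h\bmod\ell$. Both polynomials have the same roots as $\chi\bmod\ell$. If $\ell\nmid\disc h$, then $h\bmod\ell$ is squarefree, so it equals $\mu_\ell$. The primes in our list that do not divide $\disc h$ have product greater than $2(4q)^g$. It follows that $\deg h=\max_\ell\deg\mu_\ell$. Every $\mu_\ell$ of this degree equals $h\bmod\ell$, and these residues determine $h$ by the Chinese remainder theorem.

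Factor $h$ over $\ZZ$. Its degree is bounded, so this takes time $O((\log q)^3)$ \cite[Chapter 16]{GG13}. Choose one prime $\ell$ in the list with $\ell\nmid\disc h$. The $h_i$ are pairwise coprime modulo $\ell$. Hence $A[\ell]=\bigoplus_i\ker h_i(\pi)$, and $\pi$ has characteristic polynomial $h_i^{m_i}\bmod\ell$ on the $i$-th summand. Since $\theta$ is injective on $A[\ell]$,
\[
\ell^{\,m_i\deg h_i}=\#\bigl(A[\ell]\cap\ker h_i(\pi)\bigr)=\deg\gcd\bigl(f,\ \theta(h_i(\pi)\xi)-\theta(0)\bigr).
\]
We compute the right side in $k[T]/f$ using $\widetilde O(D)\log q$ operations, that is, in time $O((\log q)^{2g+2+\eps})$. This determines every $m_i$, and hence $\chi$. Replacing $\eps$ by $\eps/2$ completes the proof.
\end{proof}

\begin{proof}[Proof of the Corollary]
The systems of equations are parametrized by finitely many affine spaces over $\ZZ$. By generic flatness and constructibility, those that define smooth geometrically connected curves of genus $g$ are the points of finitely many locally closed subschemes, over each of which the curves form a smooth projective family. Nonsingular hyperelliptic Weierstrass equations give such a family as well. The relative Jacobians are abelian schemes, so Theorem \ref{thm:count} applies. The zeta function of the curve is
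\[
\frac{T^{2g}\chi(1/T)}{(1-T)(1-qT)}.\qedhere
\]
\end{proof}

\part*{Appendix: The Woods Hole formula for two multiplication maps}

Proposition \ref{prop:quad} uses a special case of the coherent fixed point formula of Atiyah--Bott \cite{AB68}, in the algebraic form for correspondences due to Verdier and Illusie \cite[Section 6]{Ill77}. We state this case and recall how it follows from duality and residues \cite{Har66}.

\begin{theorem*}
Let $A$ be an abelian variety of dimension $g$ over an algebraically closed field. Let $\varphi=[M]$ and $\psi=[r]$, where $M$ and $M-r$ are invertible in the field. Let $E$ be an ample line bundle and $u\colon\psi^*E\to\varphi^*E$ a homomorphism. For $P\in A[M-r]$, let $u_P$ be the scalar by which $u$ acts on the fibre of $E$ at $\psi(P)=\varphi(P)$. Then
\[
\tr\bigl(\Tr_\varphi\circ u\circ\psi^*\mid H^0(A,E)\bigr)=\Bigl(\frac M{M-r}\Bigr)^g\sum_{P\in A[M-r]}u_P.
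\]
\end{theorem*}

\begin{proof}
Let $\omega$ be the canonical bundle, let $\int$ be the Serre trace on $H^g(A,\omega)$, and put $\mathcal E=E\boxtimes(E^{-1}\otimes\omega)$. The identity of $E$ defines a class in $H^g(A\times A,\mathcal E)$ with support on the diagonal. If $x_i$ and $y_i$ are the same \'etale coordinates on the two factors, this class is locally the generalized fraction
\[
\begin{bmatrix}dy_1\wedge\dots\wedge dy_g\\ y_1-x_1,\ \dots,\ y_g-x_g\end{bmatrix}.
\]
Since $E$ has no higher cohomology, the K\"unneth formula gives
\[
H^g(A\times A,\mathcal E)=H^0(A,E)\otimes H^g(A,E^{-1}\otimes\omega).
\]
The diagonal class acts as the identity on $H^0(A,E)$. It therefore equals $\sum_jH_j\otimes H_j^\vee$, where $H_j$ and $H_j^\vee$ are Serre dual bases.

The differential $d\varphi-d\psi$ is the invertible scalar $M-r$. So $(\psi,\varphi)\colon A\to A\times A$ is transverse to the diagonal, with inverse image $A[M-r]$. Pull back the diagonal class, and apply $u$ and the isomorphism $\varphi^*\omega\to\omega$ given by $d\varphi$. This produces a class in $H^g(A,\omega)$.

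Pullback along $\varphi$ is adjoint to $\Tr_\varphi$ under Serre duality. So the integral of this class is
\[
\sum_j\int u(\psi^*H_j)\cdot\varphi^*H_j^\vee=\sum_j\int\Tr_\varphi\bigl(u(\psi^*H_j)\bigr)\cdot H_j^\vee,
\]
which is the trace in the statement. The integral is also the sum of the residues of the class at the points $P\in A[M-r]$. By the local expression above, the residue at $P$ is
\[
u_P\,\frac{\det d\varphi}{\det(d\varphi-d\psi)}=u_P\Bigl(\frac M{M-r}\Bigr)^g.\qedhere
\]
\end{proof}

\begin{thebibliography}{GMPS15}

\bibitem[AGS19a]{AGS19a} S. Abelard, P. Gaudry, and P.-J. Spaenlehauer, \emph{Improved complexity bounds for counting points on hyperelliptic curves}, Found. Comput. Math. 19 (2019); arXiv:1710.03448.

\bibitem[AGS19b]{AGS19b} S. Abelard, P. Gaudry, and P.-J. Spaenlehauer, \emph{Counting points on genus-3 hyperelliptic curves with explicit real multiplication}, ANTS XIII (2019); arXiv:1806.05834.

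\bibitem[AH01]{AH01} L. Adleman and M.-D. Huang, \emph{Counting points on curves and abelian varieties over finite fields}, J. Symbolic Comput. 32 (2001).

\bibitem[AB68]{AB68} M. Atiyah and R. Bott, \emph{A Lefschetz fixed point formula for elliptic complexes II}, Ann. of Math. 88 (1968).

\bibitem[BSS03]{BSS03} A. Bostan, B. Salvy, and \'E. Schost, \emph{Fast algorithms for zero-dimensional polynomial systems using duality}, Appl. Algebra Engrg. Comm. Comput. 14 (2003).

\bibitem[GG13]{GG13} J. von zur Gathen and J. Gerhard, \emph{Modern Computer Algebra}, 3rd ed., Cambridge, 2013.

\bibitem[GS92]{GS92} J. von zur Gathen and V. Shoup, \emph{Computing Frobenius maps and factoring polynomials}, Comput. Complexity 2 (1992).

\bibitem[GS12]{GS12} P. Gaudry and \'E. Schost, \emph{Genus 2 point counting over prime fields}, J. Symbolic Comput. 47 (2012).

\bibitem[GMPS15]{GMPS15} S. Guest, J. Morris, C. Praeger, and P. Spiga, \emph{On the maximum orders of elements of finite almost simple groups and primitive permutation groups}, Trans. Amer. Math. Soc. 367 (2015).

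\bibitem[Har66]{Har66} R. Hartshorne, \emph{Residues and Duality}, Lecture Notes in Math. 20, Springer, 1966.

\bibitem[Har15]{Har15} D. Harvey, \emph{Computing zeta functions of arithmetic schemes}, Proc. Lond. Math. Soc. 111 (2015).

\bibitem[HL21]{HL21} J. van der Hoeven and G. Lecerf, \emph{Fast computation of generic bivariate resultants}, J. Complexity 62 (2021).

\bibitem[HI98]{HI98} M.-D. Huang and D. Ierardi, \emph{Counting points on curves over finite fields}, J. Symbolic Comput. 25 (1998).

\bibitem[Ill77]{Ill77} A. Grothendieck and L. Illusie, \emph{Formule de Lefschetz}, SGA 5, Expos\'e III, Lecture Notes in Math. 589, Springer, 1977.

\bibitem[Ked01]{Ked01} K. Kedlaya, \emph{Counting points on hyperelliptic curves using Monsky--Washnitzer cohomology}, J. Ramanujan Math. Soc. 16 (2001).

\bibitem[KU11]{KU11} K. Kedlaya and C. Umans, \emph{Fast polynomial factorization and modular composition}, SIAM J. Comput. 40 (2011), 1767--1802.

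\bibitem[Kie22]{Kie22} J. Kieffer, \emph{Counting points on abelian surfaces over finite fields with Elkies's method}, arXiv:2203.02009.

\bibitem[Laz81]{Laz81} D. Lazard, \emph{R\'esolution des syst\`emes d'\'equations alg\'ebriques}, Theoret. Comput. Sci. 15 (1981).

\bibitem[Mum70]{Mum70} D. Mumford, \emph{Abelian Varieties}, Oxford, 1970.

\bibitem[Pil90]{Pil90} J. Pila, \emph{Frobenius maps of abelian varieties and finding roots of unity in finite fields}, Math. Comp. 55 (1990).

\bibitem[Pil05]{Pil05} J. Pila, \emph{Counting points on curves over families in polynomial time}, arXiv:math/0504570.

\bibitem[PS13]{PS13} A. Poteaux and \'E. Schost, \emph{Modular composition modulo triangular sets and applications}, Comput. Complexity 22 (2013).

\bibitem[Rou99]{Rou99} F. Rouillier, \emph{Solving zero-dimensional systems through the rational univariate representation}, Appl. Algebra Engrg. Comm. Comput. 9 (1999).

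\bibitem[Sch85]{Sch85} R. Schoof, \emph{Elliptic curves over finite fields and the computation of square roots mod $p$}, Math. Comp. 44 (1985).

\bibitem[Sek77]{Sek77} T. Sekiguchi, \emph{On projective normality of abelian varieties II}, J. Math. Soc. Japan 29 (1977).

\bibitem[Sho99]{Sho99} V. Shoup, \emph{Efficient computation of minimal polynomials in algebraic extensions of finite fields}, ISSAC 1999.

\bibitem[Vil23]{Vil23} G. Villard, \emph{Elimination ideal and bivariate resultant over finite fields}, ISSAC 2023; arXiv:2302.08891.

\end{thebibliography}
\end{document}
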